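\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\bp}{\mathbb{P}}
\newcommand{\modm}{\mathcal{M}}

\begin{document}

\title{Weil-Petersson volumes and distances between random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent The Weil-Petersson volume of the moduli space of genus $g$ hyperbolic surfaces grows roughly like $g^{2g}$, which forces two random surfaces to be about $\frac13\log g$ or more apart in the Teichm\"uller and Thurston metrics.  Rafi and Tao gave an upper bound of order $\log g$.  We prove that volume is the only obstruction: the distance between two independent random surfaces is $(\frac13+o(1))\log g$ in both metrics.
\end{abstract}

\maketitle

\section{Introduction}

For $g\geq2$, let $\modm_g$ be the moduli space of closed oriented hyperbolic surfaces of genus $g$.  Its Weil-Petersson volume $V_g$ is finite, so the normalised volume form defines a random surface.  Mirzakhani's recursion \cite{MirSim} computes the volumes $V_{g,n}({\bf L})$ for surfaces with boundary, and the cone point relation
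\[ V_{g,1}'(2\pi i)=2\pi i(2g-2)V_g\]
of Do and Norbury \cite{DNoWei} passes from these to closed surfaces.  Both are used in the proof of the following theorem.

\begin{theorem}[Mirzakhani \cite{MirGro}] \label{th:mirz}
$V_g=(4\pi^2)^{2g-3}(2g-3)!\,g^{O(1)}$.  As $g\to\infty$, a random surface has systole less than a fixed small $\delta$ with probability $O(\delta^2)$, and its Cheeger constant exceeds an absolute positive constant with probability tending to $1$.
\end{theorem}

We ask what the volume says about the distance between two surfaces.  The Teichm\"uller and Thurston distances are
\[ d_T(X,Y)=\tfrac12\inf_f\log K(f),\qquad d_L(X,Y)=\inf_f\log{\rm Lip}(f),\]
where $f:X\to Y$ runs over all orientation preserving homeomorphisms and $K(f)$ is the quasiconformal dilatation.  Rafi and Tao \cite{RTaDia} proved that the thick part of $\modm_g$ has diameter of order $\log g$ in both metrics.  Fletcher, Kahn and Markovic \cite{FKMMod} showed that it takes $g^{2g}e^{O(g)}$ balls of fixed radius to cover the thick part.  For the Weil-Petersson diameter see \cite{CPaGro,WuWei}.  These results leave the constant in front of $\log g$ undetermined.

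\begin{theorem} \label{th:main}
Let $X$ and $Y$ be independent Weil-Petersson random surfaces of genus $g$.  As $g\to\infty$,
\[ \frac{d_T(X,Y)}{\log g}\to\frac13\qquad\text{and}\qquad\frac{d_L(X,Y)}{\log g}\to\frac13\]
in probability.
\end{theorem}

Thus the best Lipschitz constant between two random surfaces is $g^{1/3+o(1)}$ and the best dilatation is $g^{2/3+o(1)}$.  The constant solves $e^{6gr}=g^{2g}$: roughly, $r=\frac13\log g$ is the radius at which a ball in Teichm\"uller space first has as much volume as $\modm_g$.  The lower bound is this comparison, which is of the kind used by Guth, Parlier and Young \cite{GPYPan} for pants decompositions.  The content of the theorem is the upper bound.  It says that a typical ball covers nearly all of $\modm_g$ as soon as its volume allows.

The proof takes $X$ apart while it assembles $Y$.  We show that a deformation of distortion about $g^{\epsilon/3}$ can split off a fraction $\epsilon$ of a random surface which is almost independent of that surface.  This is the best possible rate.  Simply repeating the step is too slow, because pieces which have been split off take no further part.  Instead we divide $X$ and $Y$ into alternating blocks.  Each block of $X$ sheds pieces, and the two neighbouring blocks of $Y$ absorb them by the same process run backwards.  Nearly the whole surface is then being deformed at all times.

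There are three stages.  In Section~\ref{sec:maps} we replace surfaces by embedded graphs and measure distortion by the total number of crossings, allowing a few handles to be added or removed for free.  In Section~\ref{sec:random} we prove the upper bound in that setting, using entropy.  In Section~\ref{sec:homeo} we turn the resulting chain of moves into a homeomorphism whose distortion is bounded everywhere.  Some consequences are given in Section~\ref{sec:use}.

\section{Maps and volumes} \label{sec:maps}
\subsection{Moves between maps.}
From now on $n=2g$ tends to infinity, and other parameters are fixed beforehand.  A {\em map} is a graph embedded in a closed oriented surface, possibly disconnected, whose faces are discs.  Maps are taken up to orientation preserving homeomorphism, and capping off boundary circles identifies them with ribbon graphs.  The {\em size} $|G|$ is twice the sum of the genera of the components.  Deleting an edge of a ribbon graph lowers its size by at most 2.

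A {\em cut graph} is a subgraph whose complement in each component of the surface is one disc.  A {\em chord diagram} is a circle with chords attached on one side.  The contour of a spanning tree of a connected cut graph, together with the remaining $|G|$ edges, is a chord diagram.  There are $e^{O(n)}$ planar maps with $O(n)$ edges, and hence
\begin{equation} \label{eq:count}
\#\{\text{maps of size $m$ with $O(n)$ edges}\}\leq n^me^{O(n)}.
\end{equation}

We write {\em few} for $O(n^{1-c})$ with some fixed $c>0$.  Until Section~\ref{sec:homeo} all maps have $O(n)$ edges and few components.  A ribbon graph is {\em drawn in} $G$ if it is embedded in the surface of $G$, transversely to $G$ and respecting its cyclic orders.  Such a graph also has $O(n)$ edges, but it may have many components.  We use two moves.
\begin{itemize}
\item A {\em redrawing} of cost $t\geq0$ replaces $G$ by another map on the same surface which has $O(n^{1+t})$ crossings with $G$.
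\item A {\em cutting}, of cost 0, cuts along few disjoint cycles of $G$ and caps off, or does the inverse.
\end{itemize}
Write $G\sim_tG'$ if the maps are joined by a bounded number of moves of total cost at most $t$.  The number of moves, and the constants in $O(\cdot)$ and ``few'', will depend only on fixed parameters.  They never depend on the particular maps or on their probability laws.  Redrawings of different components can be made simultaneously, at the largest of their costs.

\begin{lemma} \label{le:count}
At most $n^{3t|G|+o(n)}$ maps arise from $G$ by one move of cost $t$.
\end{lemma}
\begin{proof}
For a cutting there are $n^{o(n)}$ choices.  Let $G'$ be a redrawing.  Replace both maps by cut graphs of degree at most 3, and in each contract disjoint subtrees with $O(\log n)$ vertices so that $o(n)$ vertices remain.  This multiplies the number of crossings by $n^{o(1)}$, and $G'$ can be recovered in $e^{O(n)}$ ways.  Join the vertices of $G'$ to $G$ by a forest running beside $G'$.  Now $G'$ meets each complementary polygon in disjoint chords.  Triangulate the polygon by dyadic diagonals, which cross each chord $O(\log n)$ times.

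The triangulation has $3|G|+o(n)$ edges, and there are $n^{o(n)}$ possibilities for it.  The edges of $G'$ are disjoint arcs between its vertices.  Up to $e^{O(n)}$ choices they are determined by their minimal intersection numbers with its edges, and these add up to at most $n^{1+t+o(1)}$.
\end{proof}

\subsection{Triangulated hyperbolic surfaces.}
Fix $\delta>0$ and call $X$ {\em thick} if its systole is at least $\delta$.  For thick $X$, let $T(X)$ be the Delaunay triangulation of a maximal $\delta/10$-separated set, chosen measurably.  It has bounded degree and $O(n)$ triangles, uniformly bi-Lipschitz to equilateral ones.

\begin{lemma} \label{le:vol}
The thick surfaces with a given map $T(X)$ have Weil-Petersson volume at most $e^{O(n)}$.  If $X$ and $Y$ are thick and either distance from $X$ to $Y$ is at most $t\log n$, then $T(X)$ is a redrawing of $T(Y)$ of cost $t$.
\end{lemma}
\begin{proof}
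Surfaces with the same triangulation lie in a Teichm\"uller ball of bounded radius.  The Bers embedding based at any point has image between the balls of radius $1/2$ and $3/2$ in the Nehari norm, and the Teichm\"uller metric is its Kobayashi metric \cite{GarTei}.  So on the Nehari ball $B$ of radius $1/4$ the Teichm\"uller and Nehari norms are comparable, with absolute constants.  The Weil-Petersson norm is at most $O(\sqrt g)$ times the Teichm\"uller norm.  Hence the volume of $B$ is at most that of a Euclidean ball of radius $O(\sqrt g)$ in dimension $6g-6$, which is $e^{O(g)}$.  Also, $B$ contains a Teichm\"uller ball of some absolute radius, which is covered by $e^{O(g)}$ balls of half that radius.  Iterating, a ball of bounded radius is covered by $e^{O(g)}$ sets such as $B$.

For the second statement, a map which is $L$-Lipschitz or $L^2$-quasiconformal has $\int_X|Df|=O(Ln)$.  Move the vertices of both triangulations at random by a small fixed amount.  The image of the first graph has expected length $O(Ln)$, and so it has $O(Ln)$ expected crossings with the second.
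\end{proof}

By Theorem~\ref{th:mirz}, $V_g=n^{n+o(n)}$.  For a given thick $Y$, Lemmas~\ref{le:count} and \ref{le:vol} show that the thick $X$ within distance $t\log n$ have volume at most $n^{3tn+o(n)}$.  This is $o(V_g)$ when $t<1/3$.  Letting $\delta\to0$ proves the lower bounds in Theorem~\ref{th:main}.

\subsection{Splitting a map.}

\begin{lemma} \label{le:split}
Suppose $\Gamma\sqcup\Gamma'$ is drawn in $G$ with $O(n^{1+t})$ crossings, where $\Gamma$ has few components and each component of $\Gamma'$ has one face.  Then $G\sim_t\Gamma\sqcup E$, where $|E|=|G|-|\Gamma|$ and $E$ contains a subdivision of $\Gamma'$.  Only one move has non-zero cost.
\end{lemma}
\begin{proof}
Replace $\Gamma$ by its own cut graph.  Then $\Gamma\sqcup\Gamma'$ separates no component of the surface, so it extends to a cut graph inside its overlay with $G$.  After pruning added leaves and suppressing vertices of degree 2, this has $O(n)$ edges and is a redrawing of cost $t$.  Add the boundary circles of a neighbourhood of $\Gamma$, cut along them, and restore the deleted edges of $\Gamma$.
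\end{proof}

Suppose that a ribbon graph consists of circles with chords attached on one side, and divide the chords into $K$ ordered blocks.  Thicken the union of the circles and the first $i-1$ blocks.  The $i$th {\em layer} consists of the chords of block $i$ and the boundary circles of this thickening which they meet.  Using thickenings of increasing width, the layers are drawn disjointly, running $O(K)$ times along each edge.

\begin{lemma} \label{le:layer}
Let $\Gamma$ be a connected one-face ribbon graph of size $m_1+...+m_K$, with each $m_i$ even.  Its thickening contains disjoint one-face graphs of sizes $m_1,...,m_K$ which run $O(K)$ times along each edge.
\end{lemma}
\begin{proof}
Pass to a chord diagram.  The intersection matrix of the chords is skew and nonsingular, so by taking Schur complements we can order the chords to make every leading principal submatrix of even order nonsingular.  With consecutive blocks of $m_i$ chords, the $i$th layer has one circle and size $m_i$.  Take a cut graph of each layer.
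\end{proof}

A {\em handle} is a connected one-face ribbon graph of size 2.  A map is {\em trivial} if it consists of handles attached to the leaves of a forest.  Two trivial maps of equal size are related by $\sim_0$: make both connected, put the handles along the equator of a sphere, and draw one tree in each hemisphere.  If $j$ disjoint handles are drawn in $G$ with $O(n^{1+t})$ crossings, then
\begin{equation} \label{eq:triv}
G\sim_tT\sqcup E,\qquad T\text{ trivial},\quad|T|=2j,\quad|E|=|G|-2j.
\end{equation}
Indeed, by Lemma~\ref{le:split} we may assume that $G$ contains the handles.  Join them by a forest running beside $G$ and apply that lemma again.

\begin{lemma} \label{le:handle}
A ribbon graph of size $m$ with $O(m)$ edges contains a handle with $O(\log m)$ edges.
\end{lemma}
\begin{proof}
As in \cite{AweCom}, grow a ball until the edges leaving it are a small fixed fraction of those inside, remove it, and repeat.  This deletes fewer than $m/2$ edges and leaves components of radius $O(\log m)$.  One of them has positive genus, so two fundamental cycles of a shortest path tree have non-zero intersection number.  Their union is a handle.
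\end{proof}

\subsection{Changing a small part of a map.}

\begin{lemma} \label{le:edit}
For $a,\alpha>0$ there is $\beta>0$ with the following property.  Suppose $|G|=|G'|\geq an$, and a ribbon graph $\Gamma$ with $|\Gamma|\geq|G|-\beta n$ is drawn in $G$ and in $G'$ with $O(n^{1+t})$ and $O(n^{1+t'})$ crossings.  Then $G\sim_{t+t'+\alpha}G'$.
\end{lemma}
\begin{proof}
Take a large integer $d$, and put $\lambda=1/(d+1)$ and $K=\lceil n^{\lambda}\rceil$.  Few components of $\Gamma$ have size more than $K$.  Split these off by Lemma~\ref{le:split}, and turn the others into a trivial map by Lemma~\ref{le:layer} and (\ref{eq:triv}).  This gives
\[ G\sim_{t+\lambda}B\sqcup E,\qquad G'\sim_{t'+\lambda}B\sqcup E'\]
with the same $B$, and $|E|=|E'|\leq\beta n$.  So it suffices to replace $E$ by a trivial map at small cost, in the presence of $B$.  We need two facts.

First, for small $\sigma$, a trivial map of size at most $\sigma n$ can be split off $B$ at cost $O(\sigma/a)$.  Take $B$ to be a connected trivalent cut graph, of size $m$.  Remove handles one at a time, keeping a trivalent spine of their complement.  Its edges are paths in $B$, of total length $\Lambda$ say.  Ignore its $m/10$ longest edges and apply Lemma~\ref{le:handle}, to find a handle of length $O(\Lambda\log n/m)$.  Replacing the handle by its boundary circle gives the next spine, and multiplies $\Lambda$ by $1+O(\log n/m)$.  Hence $\Lambda$ stays below $n^{1+O(\sigma/a)}$, and (\ref{eq:triv}) applies.

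Second, for any map $D$ there is a trivial $T$ of size $O(d|D|)$ with $T\sim_{3\lambda}D\sqcup D'$ for some $D'$.  Take $D$ to be a trivalent cut graph.  Send its vertices to independent random nodes of $\{1,...,K\}^{d-1}$, and route each edge by correcting one coordinate at a time.  With high probability each node lies on at most $n^{3\lambda}$ routes.  For each ordered pair of adjacent nodes which is used, add to $D$ a new cycle crossing, in the same direction, every edge routed through that pair.  The resulting map has $O(d|D|)$ edges and contains $D$, so it is $\sim_0D\sqcup D'$.  The new cycles are disjoint and few.  Cutting along them leaves components with $O(n^{3\lambda})$ edges, which become trivial at cost $3\lambda$ by Lemma~\ref{le:layer}.

Now make $E_0=E$ connected.  Obtain $E_{i+1}$ from $E_i$ by splitting each component into $K$ nearly equal parts, so that $E_i\sim_{\lambda}E_{i+1}$.  The components of $E_d$ have size $O(K)$, and we can take $E_{d+1}$ to be trivial.  Making these steps in succession would cost 1.  Instead, put $D=E_1\sqcup...\sqcup E_d$ and use the two facts to get $B\sim B'\sqcup D$ for some $B'$.  Then make all the steps at once:
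\[ B\sqcup E\sim B'\sqcup E_0\sqcup...\sqcup E_d\sim_{\lambda}B'\sqcup E_1\sqcup...\sqcup E_{d+1}\sim B\sqcup E_{d+1}.\]
The total cost is $O(\lambda+d^2\beta/a)$.  Choose $d$ large and then $\beta$ small.
\end{proof}

\section{Random maps} \label{sec:random}
\subsection{Entropy.}
Write $H$ for Shannon entropy and $I$ for mutual information.  A random map of fixed size $m$ is {\em generic} if $H(G)\geq m\log n-o(n\log n)$, which by (\ref{eq:count}) is as large as possible.  By Lemma~\ref{le:vol}, $T(X)$ is generic when $X$ is a random thick surface.  The aim of this section is the following.

\begin{theorem} \label{th:maps}
Let $\alpha>0$, and let $G$ and $G'$ be independent generic maps of the same size $n-o(n)$.  For large $n$, $G\sim_{1/3+\alpha}G'$ with probability at least $1-\alpha$.
\end{theorem}

We use the standard fact that a uniformly random chord diagram or trivalent ribbon graph has $O(\log n)$ faces on average, and that the mean of $2^{\#\text{faces}}$ is $n^{O(1)}$.  It follows by tracing faces one edge at a time, since a step closes a face with probability $O(1/j)$ when $j$ edges remain.  The same holds for two circles joined by edges in a uniformly random cyclic order.

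The first lemma says that all laws of nearly maximal entropy are close to each other.  Its proof adapts the leftover hash lemma of \cite{ILLPse}.

\begin{lemma} \label{le:couple}
For $a,\alpha>0$ there is $\eta>0$ with the following property.  Let $G$ and $G'$ be random maps of size $m\in[an,2n]$, and let $\Xi$ be a random variable defined jointly with $G$.  Suppose that $H(G|\Xi)$ and $H(G')$ are at least $(m-\eta n)\log n$.  Then there is a coupling in which $G'$ is independent of $\Xi$, and $G\sim_{\alpha}G'$ with probability at least $1-\alpha$.
\end{lemma}
\begin{proof}
By (\ref{eq:count}) and Markov's inequality we can condition on $\Xi$, after decreasing $\eta$, and so omit it.  Put $\lambda=\alpha/10$, $K=\lfloor n^{\lambda}\rfloor$ and $s=\lfloor m/K\rfloor$.  Let $D$ be the union of $K$ independent uniform chord diagrams with $s$ chords, enlarged to size $m$ by a trivial map.  It suffices to couple $G$ to $D$, since the same argument applies to $G'$.  Choose $\zeta$ small, then $\ell$ large, and then $\eta$ small.

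By Lemma~\ref{le:count} we may take $G$ to be a chord diagram, that is, a matching $\mu$ of $2m$ sites on a circle.  Order its chords by choosing $x_t$ uniformly from the unused sites and putting $y_t=\mu(x_t)$.  Let $\nu_t$ be the law of $y_t$ given $x_1,y_1,...,x_t$.  The mean entropies of the $\nu_t$ add up to $H(\mu)$, and each is at most $\log 2m$.  So if $A_t$ is a set of at most $n^{1-\lambda/2}$ sites determined by $x_1,y_1,...,x_t$, then
\begin{equation} \label{eq:spread}
\sum_t\bp(y_t\in A_t)\leq(2\eta/\lambda+o(1))n.
\end{equation}

Independently, mark each of the $2m$ arcs of the circle with probability $\zeta$.  Cut the circle at the marked arcs and rejoin the ends by a uniformly random permutation $\sigma$.  Call the result $G^*$, after enlarging it to size $m$ by a trivial map.  With high probability it shares with $G$ a subgraph of size $m-O(\zeta n)$.

Divide the chords into consecutive blocks of $s$, and consider the $i$th layer of $G^*$.  To find its circles, take the faces of the diagram formed by the original circle and the earlier blocks, cut them at the marked arcs into {\em segments}, and rejoin these by $\sigma$.  Whatever the matching, its order and the marks may be, the segments are rejoined by a uniform permutation.  This has $O(\log n)$ cycles on average.  Writing its cycles one after another, as in Foata's bijection, gives a uniform linear order on the segments.  Divide this order into $w=\lceil s/\zeta\rceil$ {\em windows} with nearly equal numbers of segments.

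Call a site {\em regular} for block $i$ if it lies on a segment with at most $\ell$ arcs.  The number of faces with at most $\ell$ arcs increases only when $y_t$ is within $\ell$ arcs of $x_t$ along a face.  So by (\ref{eq:spread}) the mean number of irregular sites is $O(\ell\eta/\lambda+e^{-\zeta\ell/3})n$, which we can make less than $\zeta^2n$.  Ignore the last $\zeta m$ chords.  Each block is a uniform sample of the remaining chords, so on average $O(\zeta n)$ endpoints are irregular for their block.  By (\ref{eq:spread}) again, on average $O(\zeta n)$ indices have $\nu_t(y_t)>n^{-1+\lambda/2}$.

Remove these exceptional outcomes from the conditional law of $x_t$ or $y_t$.  Each segment then has mass $O(n^{-1+\lambda/2})$, and these masses do not depend on $\sigma$.  A window is a uniform sample of the segments.  Computing variances, the expected total deviation of the masses of the windows from their mean is
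\[ O\big((wn^{-1+\lambda/2})^{1/2}\big)+o(1)=o(1).\]
We can therefore couple the windows of the endpoints, one at a time, to independent uniform windows, with $O(\zeta n)$ disagreements on average.

Use the independent windows to build $D$, ordering the endpoints within a window at random.  Delete each chord which has a disagreement, or has an endpoint sharing its window.  Also delete the arcs at which the linear order passes from one cycle to the next, or returns to its start.  What remains is a common subgraph of $D$ and of the layers of $G^*$, of mean size $m-O(\zeta n)$.  It is drawn in $G^*$ with $O(n^{1+\lambda})$ crossings.  Markov's inequality and two applications of Lemma~\ref{le:edit} finish the proof.
\end{proof}

\subsection{Zipping.}
We now construct a deformation which produces entropy at the largest rate allowed by Lemma~\ref{le:count}, and which leaves a record of itself.  It reverses the operation of cutting a surface along long arcs, and is related to the zippered rectangles of Veech \cite{VeeGau}.

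Fix $c\in(0,1/20)$ and $\kappa\in(0,1)$, and let $m$ be proportional to $n$.  Put
\[ r=\lfloor c\log n\rfloor,\quad s=\lfloor n/\log^4n\rfloor,\quad J=\lfloor\kappa m/s\rfloor,\quad k=Js,\]
\[ \theta=\kappa c/1000,\quad b=3\theta(m+k/2),\quad \xi_i=n^{10-\theta i/k}.\]
Choose $G_0$ uniformly from the trivalent ribbon graphs with $3m$ edges, girth more than $3r$ and at most $\sqrt n$ faces.  There are $n^{m-o(n)}$ of these.  Indeed, a random trivalent graph has girth more than $3r$ with probability $\exp(-O(2^{3r}))$ when $2^{6r}=o(n)$ \cite{MWWSho}, and this is far larger than the probability of more than $\sqrt n$ faces.  Give the edges independent uniform integer lengths in $[\xi_0,2\xi_0]$.

Suppose that $G_i$ has been defined, with total length $\Lambda_i$.  The boundary of its thickening has length $2\Lambda_i$.  Choose a uniform integer between $r\Lambda_i/1000m$ and $(r+1)\Lambda_i/1000m$, and two boundary arcs of that length with independent uniform integer starting points.  Glue the arcs together, reversing orientation.  This {\em zip} identifies two paths of $G_i$ and creates a vertex at each end, giving $G_{i+1}$.  We make $k$ zips, in $J$ {\em generations} of $s$, and condition each one on the following.
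\begin{enumerate}
\item[(a)] Each arc passes fewer than $r/2$ corners.
\item[(b)] The two paths are more than $3r$ edges apart.
\item[(c)] They avoid the paths zipped earlier in the same generation.
\item[(d)] $G_{i+1}$ is trivalent, and its edges have length at least $\Lambda_i/mr^2$.
\end{enumerate}
Note that $\Lambda_i=m\xi_in^{o(1)}$.  The conditions hold with probability at least $1/2$.  There are at most $12m$ corners, so by Markov's inequality (a) fails with probability less than $1/10$.  Given (a), condition (b) excludes at most $n^{4c}$ edges of length at most $2\xi_0$.  Condition (c) excludes a fraction $O(sr^2/m)$ of the starting points.  If (d) fails, then one of $O(r)$ points on the arcs falls within $\Lambda_i/mr^2$ of a corner, which has probability $O(1/r)$.

The girth stays above $3r$.  For a cycle of $G_{i+1}$ which is not the image of a cycle of $G_i$ either travels from one of the two paths to the other, or makes at least two excursions from a path to itself, each with more than $2r$ edges.

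There are at most $2\sqrt n$ faces longer than $\Lambda_i/\sqrt n$, and a zip increases the number of shorter faces with probability $O(1/\sqrt n)$.  So with probability $1-o(1)$ no $G_i$ has more than $n^{2/3}$ faces.  We condition on this too.

Write ${\bf W}$ for the metric graph $G_k$ and $W$ for its underlying map.  The {\em history} $\omega$ consists of the metric graph $G_0$ and the unordered set of zips in each generation.  The zips of generation $j$ end at $2s$ corners of $G_{js}$, which we call {\em sites}, and define a matching $\mu_j$ of these.  List the sites along the faces, one face after another, and let $Z_j$ be the resulting chord diagram.  A zipped path has at most $r$ edges, so by the girth it is determined by its ends.  Therefore, given the metric graph $G_{js}$ and the sites,
\begin{equation} \label{eq:list}
\begin{gathered}
\text{each $\mu_j(x)$ has $O(n^c)$ possible values,}\\
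\text{and $\mu_j$ determines $G_{(j-1)s}$ and the zips of generation $j$.}
\end{gathered}
\end{equation}

\begin{lemma} \label{le:zip}
The construction has the following properties.
\begin{enumerate}
\item[(i)] $W\sim_{\theta+o(1)}G_0\sqcup Z_1\sqcup...\sqcup Z_J\sqcup E$ with $|E|=o(n)$, and only one move has non-zero cost.
\item[(ii)] At most $n^{b+o(n)}$ histories end at a given ${\bf W}$, and $H(\omega|{\bf W})\geq(b-o(n))\log n$.
\item[(iii)] Both $H(W)$ and $H(G_0\sqcup Z_1\sqcup...\sqcup Z_J)$ are at least $(m+k-o(n))\log n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i<i'$ the graph $G_i$ is embedded in the thickening of $G_{i'}$.  Suppose that it runs $t_e$ times along the edge $e$.  Zipping preserves the lengths of paths, so by (d)
\begin{equation} \label{eq:load}
\sum_et_e\leq mr^2\Lambda_i/\Lambda_{i'}=n^{1+\theta(i'-i)/k+o(1)}.
\end{equation}
The region between the thickenings of $G_{(j-1)s}$ and $G_{js}$ contains the boundary circles of the latter, with one chord along each zip.  By (\ref{eq:load}) these $J$ graphs and $G_0$ are drawn disjointly in $W$ with $n^{1+\theta+o(1)}$ crossings.  Split them off by Lemma~\ref{le:split}.  Then join the few circles of the $j$th graph through new tubes, and split off $Z_j$.  This proves (i).

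To count histories, let $i<i'$ be multiples of $s$.  Near a vertex of $G_{i'}$, the graph $G_i$ consists of disjoint arcs round the three corners and at most one tripod.  So $G_i$, with its lengths and its embedding, is determined by the numbers $t_e$ and the set of vertices which carry a tripod.  Each other vertex is the end of one zip.  Record the edge by which that zip leaves, and its generation.  The zips can then be traced through the gaps between the strands of $G_i$.  There are $3(m+i')$ edges, so by (\ref{eq:load}) the number of possibilities is at most
\[ n^{3(m+i')\theta(i'-i)/k+o(n)}.\]
Multiply these bounds over a fixed partition of $[0,k]$, and then let its relative mesh tend to zero.  This gives the bound $n^{b+o(n)}$.

The $i$th zip has $n^{2+o(1)}\xi_i^3$ nearly equally likely outcomes, and a history arises from at most $n^k$ orderings.  Hence
\begin{align}
e^{H(\omega)}&\geq n^{m+k-o(n)}\xi_0^{3m}\prod_{i<k}\xi_i^3 \label{eq:hist}\\
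&=n^{b-o(n)}\cdot n^{m+k}\cdot\xi_k^{3(m+k)}. \nonumber
\end{align}
Up to $n^{o(n)}$, the last three factors bound the number of histories given ${\bf W}$, the number of maps $W$, and the number of choices of lengths on $W$.  So each bound is attained in entropy, which proves (ii) and the first half of (iii).

Finally, up to $n^{o(n)}$ choices in all, the diagrams $Z_j$ tell us how the $2s$ arcs of each generation are paired along the boundary of $G_{(j-1)s}$.  Given these and the map $G_0$, the history is determined by the lengths on $G_0$, the set of $2s$ starting points in each generation, and the lengths of the zips.  There are at most $n^{o(n)}\xi_0^{3m}\prod\xi_i^3$ choices for these, so (\ref{eq:hist}) gives the rest of (iii).
\end{proof}

\subsection{An independent piece.}
The record $Z_1\sqcup...\sqcup Z_J$ has size about $k$, while its entropy given ${\bf W}$ is only about $b\log n$.  We compress it to size about $b$ by a version of the random tree codes of Elias \cite{EliCod}.  Let $h_1,...,h_J$ be uniform cyclic permutations of $\{1,...,2s\}$, independent of each other and of $\omega$.  Let $A_j$ consist of two circles joined by $2s$ edges, which meet the first circle in the standard order and the second in the order $h_j$.  Put $A=A_1\sqcup...\sqcup A_J$.  It has size at most $2k$ and entropy $(2k-o(n))\log n$.

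\begin{lemma} \label{le:hash}
With probability $1-o(1)$ we have $Z_1\sqcup...\sqcup Z_J\sqcup A\sim_0U\sqcup E$ for random maps $U$ and $E$ satisfying
\[ |U|\leq b/(1-4c),\qquad H(U|W,A)\geq(b-o(n))\log n.\]
\end{lemma}
\begin{proof}
Treat $j=J,J-1,...,1$ in turn, and write $\mu=\mu_j$ and $h=h_j$.  Glue the circle of $Z_j$ to the first circle of $A_j$.  The result contains the chord diagram of $\mu$ with its sites in the order $h$, whose faces on the side of the chords are the cycles of $h\mu$.  For a set $S$ of sites, let $U_j$ consist of the circle of this diagram, parallel copies of the faces which meet $S$, and a short edge from the circle to the face beside each site of $S$.  Then $|U_j|\leq|S|$.  Together with $S$ and $O(s)$ further bits, $U_j$ determines the first return map of $h\mu$ on $S$.  We can split off $U=U_1\sqcup...\sqcup U_J$ at no cost by Lemma~\ref{le:split}.  It remains to choose the sets $S$.

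Walk along the cycles of $h\mu$, revealing one value of $\mu$ and one of $h$ at each step.  When a cycle closes, restart at the least unvisited site.  By the {\em past} we mean ${\bf W}$, all the data of the generations already treated, the present sites, and the walk so far.  Given the past, $\mu$ is independent of the unrevealed part of $h$.

Divide the walk into {\em stretches}.  The {\em weight} of a stretch is the probability, given the past at its start, that $\mu$ takes the values seen along it.  End a stretch as soon as its weight is less than $n^{-1+3c}$, or it has $\lceil\log n\rceil$ steps, or the cycle closes.  Stop when a stretch ends with fewer than $s/\log n$ sites unvisited.  Let $S$ be the set of ends of stretches.

We claim that, except with probability $n^{-c+o(1)}$, a stretch is determined by the past, by $h$ and by its final site.  By (\ref{eq:list}), the probability that one of its steps has conditional probability less than $n^{-2c}$ is $O(n^{-c}\log n)$.  Otherwise its weight is at least $n^{-1+c}$.  Now take two conditionally independent samples $\mu$ and $\mu'$, and follow both stretches together, with the same $h$.  If they are different but end at the same site, then after diverging they use a common value of $h$.  At the first such time, a newly revealed value of $h$ has landed in a specified set of $O(\log n)$ sites.  This has probability $n^{-1+o(1)}$.  Hence the probability that the true stretch shares its final site with another possible stretch of weight at least $n^{-1+c}$ is at most $n^{1-c}\cdot n^{-1+o(1)}$.  This proves the claim.

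By (\ref{eq:list}) we can now recover $\omega$ from ${\bf W}$, the $h_j$ and $U$, together with extra data of entropy $o(n\log n)$.  The extra data consist of the sites, the sets $S$, the $O(s)$ bits above for each $j$, the exceptional stretches, and the values of $\mu$ at unvisited sites.  Lemma~\ref{le:zip}(ii) gives the entropy bound.

The product of the weights of all stretches is at least $\bp(\omega|{\bf W})$.  By Lemma~\ref{le:zip}(ii) this is at least $n^{-b-o(n)}$ with probability $1-o(1)$.  In that case at most $b/(1-3c)+o(n)$ stretches end because of their weight.  With probability $1-o(1)$ there are $o(n)$ others, which bounds $|U|$.
\end{proof}

\begin{lemma} \label{le:gate}
For $\eta>0$ and all sufficiently small $\epsilon>0$ the following holds, for any $a\in(0,1]$ and $\alpha>0$.  Suppose we are given generic laws for maps $W$, $U$ and $F$, with
\[ |W|=|U|+|F|=(a+o(1))n,\qquad|U|=(\epsilon+o(1))|W|.\]
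They can be coupled so that $U$ and $F$ are independent,
\[ I(U;W)\leq\eta|U|\log n,\]
and with probability at least $1-\alpha$ there is a chain from $W$ to $U\sqcup F$ in which one move costs at most $(1+\eta)\epsilon/3$ and the others cost at most $\alpha$ in total.
\end{lemma}
\begin{proof}
We may assume that $\eta$ is small.  Take $c=\eta/5$, and choose $m$ and $\kappa$ so that, up to $o(n)$,
\[ m+3k=an,\qquad b/(1-4c)=\epsilon an.\]
Then $\kappa=O(\epsilon/c)$ and $\theta\leq(1+3\kappa)\epsilon/3$, which is less than $(1+\eta)\epsilon/3$ for small $\epsilon$.

Let $W^*$ be the union of the zipped map and $A$, brought to the exact size required by adding a trivial map of size $o(n)$.  Lemmas~\ref{le:zip} and \ref{le:hash} give a chain from $W^*$ to some $U^*\sqcup F^*$, with one move of cost $\theta+o(1)$ and the others free.  We can adjust the total size by a cutting, and move part of $G_0$ from $F^*$ to $U^*$ by Lemma~\ref{le:layer}, so that both have the required sizes.  On the exceptional event define them arbitrarily.

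By Lemma~\ref{le:zip}(iii), $W^*$ is generic.  The same statement and Lemma~\ref{le:count}, applied to the free moves, show that $U^*\sqcup F^*$ is generic.  So $U^*$ is generic, and $F^*$ is generic given $U^*$.  By (\ref{eq:count}) and Lemma~\ref{le:hash},
\[ I(U^*;W^*)\leq(|U^*|-b+o(n))\log n=(4c+o(1))|U^*|\log n.\]
Apply Lemma~\ref{le:couple} three times.  Sample $W$ from $W^*$, then $U$ from $U^*$, and then $F$ from $(F^*,U^*,U)$ in such a way that it is independent of $(U^*,U)$.  The data processing inequality gives $I(U;W)\leq I(U^*;W^*)$.
\end{proof}

\subsection{Alternating blocks.}
The last step passes information along a long chain of blocks, with losses only at the ends.  It resembles spatial coupling in coding theory \cite{KRUThr}.

\begin{proof}[Completion of the proof of Theorem~\ref{th:maps}]
Choose $\eta$ small and an integer $q$ large in terms of $\alpha$.  Then choose $N$ so that Lemma~\ref{le:gate} holds with $\epsilon=1/(N+1)$.  Let $u$ be the largest even integer with $(2q+1)N(N+1)u/2\leq|G|$.  The bounded difference is made up by a trivial map, which we suppress.  Fix a generic law for each size.

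Apply Lemma~\ref{le:gate} repeatedly, as a Markov chain, to get steps
\[ W_t\longrightarrow U_t\sqcup U_t'\sqcup W_{t+1},\qquad t=0,...,N-1,\]
\[ |W_t|=(N-t)(N+1)u,\quad|U_t|=(N-t)u,\quad|U_t'|=(t+1)u.\]
Here $F=U_t'\sqcup W_{t+1}$ is given the product law, and $W_N$ is empty.  All the $U_t$ and $U_t'$ are independent.  So the lists
\[ P=(U_0,...,U_{N-1}),\qquad P'=(U_{N-1}',...,U_0')\]
are independent and have the same law.  By the chain rule and the Markov property,
\begin{equation} \label{eq:block}
I(P;W_0)\leq\sum_tI(U_t;W_t)\leq\eta|P|\log n.
\end{equation}

Take independent lists $P_0,...,P_{2q}$ with this law.  For $j=1,...,2q$, take conditionally independent copies of the Markov chain with $(P,P')=(P_{j-1},P_j)$, and let the block $B_j$ be the initial map of the $j$th copy.  Given $P_{j-1}$, the block $B_j$ is independent of $B_1,...,B_{j-1}$.  So by (\ref{eq:block}),
\[ I(B_j;B_1,...,B_{j-1})\leq\eta|P|\log n.\]
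Put
\[ G_{\rm odd}=B_1\sqcup B_3\sqcup...\sqcup B_{2q-1}\sqcup P_{2q},\qquad G_{\rm even}=P_0\sqcup B_2\sqcup...\sqcup B_{2q}.\]
The parts of $G_{\rm odd}$ are independent, so it is generic.  Since $|P|\leq|G|/(2q+1)$, the last inequality gives
\begin{equation} \label{eq:indep}
H(G_{\rm even}|G_{\rm odd})\geq(1-\eta-1/q-o(1))|G|\log n.
\end{equation}

To pass from $G_{\rm odd}$ to $G_{\rm even}$, run the odd chains forwards and the even chains backwards.  Number the entries of each list from 0 to $N-1$.  In step $t$, an odd block $j$ sheds entry $t$ of $P_{j-1}$ and entry $N-1-t$ of $P_j$.  To undo step $N-1-t$, an even block $j$ needs entry $N-1-t$ of $P_{j-1}$ and entry $t$ of $P_j$.  These are exactly the pieces shed in step $t$ by its two neighbours, except that $P_{2q}$ is there from the start.  Thus the even blocks can follow one round behind the odd ones.

There are $N+1$ rounds.  In each round make all the expensive moves simultaneously.  Taking the $\alpha$ of Lemma~\ref{le:gate} small compared with $\alpha/qN$, we get, with probability at least $1-\alpha$, a chain of total cost at most
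\[ (N+1)\cdot\frac{1+\eta}{3(N+1)}+\alpha\leq\frac13+2\alpha.\]

By Lemma~\ref{le:couple}, sample $G$ from $G_{\rm odd}$.  By the same lemma and (\ref{eq:indep}), couple $G_{\rm even}$ to a copy of $G'$ which is independent of $(G,G_{\rm odd})$.  Each coupling adds at most $\alpha$ to the cost and to the probability of failure.  Replacing $\alpha$ by $\alpha/4$ proves the theorem.
\end{proof}

\section{From moves to homeomorphisms} \label{sec:homeo}
\subsection{Tubes.}
A redrawing controls distortion only on average, and a cutting is not a homeomorphism at all.  We repair both defects using a supply of spare handles.

Fix a small $\gamma>0$ and put $R=n^{\gamma}$.  A number is {\em small} if it is $O(R^C)$, where the exponent $C$ may depend on the number of moves in a chain but not on $\gamma$.  A map is {\em tame} if its vertices and faces have small degree.  Two tame maps on the same surface are {\em $L$-close} if
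\begin{itemize}
\item each edge of either has at most a small multiple of $L$ crossings, and
\item each face of either contains a small number of vertices of the other.
\end{itemize}
Maps are {\em $L$-equivalent} if they are joined by a sequence of $L_i$-close pairs with $\prod L_i\leq L$, whose length is bounded independently of $\gamma$.

To add a {\em tube} to a map, make two holes in its faces, join each by an edge to a vertex of its face, and glue their boundaries together.  A {\em stabilisation} adds spheres, each carrying a map with a small number of edges, and then adds tubes, with a small number of holes in each face.  Maps are {\em stably $L$-equivalent} if they have $L$-equivalent stabilisations.

We use two remarks repeatedly.  First, suppose two tame maps agree outside disjoint discs, each containing a small number of edges and the same holes.  Then they are 1-close, since in each disc both can be drawn with a small number of straight segments.

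Second, if two maps are $L$-close, then any stabilisation of one is $L$-equivalent to a stabilisation of the other, with the same spheres and number of tubes.  To see this, move each hole next to a vertex of the first map.  Each face of the second map then contains a small number of holes.  Join these to its boundary by edges which cross each arc of the first map in that face a small number of times.  It follows that stable equivalences can be composed, and that the numbers of spheres and tubes add.

\begin{lemma} \label{le:refine}
Let $P$ and $Q$ be cut graphs of one surface, of bounded degree, with $O(e)$ edges and $O(Le)$ crossings.  They can be refined to $L$-close maps by adding $O(e/R)$ vertices and edges.  Also, a bounded degree triangulation with $O(e)$ edges which contains $P$ is $1$-close to such a refinement of $P$.
\end{lemma}
\begin{proof}
Triangulate the overlay of $P$ and $Q$ with bounded degree, using zigzag diagonals.  For each of $P$ and $Q$, choose a spanning forest of the dual graph which does not cross it.  Cutting an edge of this forest divides a face into two discs.  It adds to the map one edge of the triangulation, extended at each end along edges not dual to the forest, and so it creates at most two vertices.

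Give each triangle the weight $1/L$, plus the number of its corners at current vertices of either map.  The total weight is initially $O(e)$.  While a face of either map has weight more than $R$, cut it into two faces of weight at least $R/4$.  Each cut adds $O(1)$ to the total weight, so the process stops after $O(e/R)$ cuts.  Every face then has at most $RL$ triangles and meets at most $R$ vertices of the two maps.  After a perturbation the maps are $L$-close.  For the last statement, apply the same process to the given triangulation, with $L=1$.
\end{proof}

\begin{lemma} \label{le:stable}
If tame maps satisfy $G\sim_tG'$ and $\gamma$ is sufficiently small, then they are stably $n^t$-equivalent, using $O(n/R)$ spheres and tubes.
\end{lemma}
\begin{proof}
Consider one move between maps with $O(e)$ edges.  Replace each map by a bounded degree triangulation with $O(e)$ edges which contains it, after expanding its vertices into trees.  A tame map is 1-close to this triangulation.  For a cutting, add one tube for each cut cycle, after which the move is a redrawing with $O(e)$ crossings.  For a redrawing with $O(Le)$ crossings, choose a cut graph in each map.  By Lemma~\ref{le:refine}, each triangulation is 1-close to a refinement of its cut graph, and the cut graphs have other refinements which are $L$-close.  So we must compare two such refinements $P_1$ and $P_2$ of the same cut graph $P$.

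Ignore components on which neither differs from $P$.  Let $C$ be a thin neighbourhood of the vertices of $P$ and of the edges subdivided in neither refinement.  Its complement $D_i$ is cut by the other edges of $P_i$ into $O(e/R)$ polygons.  Write $D_2^-$ for the mirror image of $D_2$.  Gluing along $\partial C$ gives a tame map $E=D_1\cup D_2^-$ with $O(e/R)$ edges.  We claim that
\begin{equation} \label{eq:theta}
P_1\text{ is stably 1-equivalent to }P_2\sqcup E,
\end{equation}
using $O(e/R)$ spheres and tubes.  In $P_2\sqcup E$, join each polygon of $D_2$ to its mirror image by a tube.  For each interior edge of $D_2$ there is a closed curve which crosses only that edge and its mirror image, passing through the tubes on either side.  Cut along these disjoint curves.  We get one sphere for each interior vertex of $D_2$, and the surface $C\cup D_1$ with a collar inserted along $\partial C$.  So the same surface carries a stabilisation of $P_1$.  Every part of this construction lies in a small number of adjacent faces, so the two stabilisations are 1-close.  This proves (\ref{eq:theta}).  For a closed tame map $E$, the same construction shows that
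\begin{equation} \label{eq:pair}
E\sqcup E^-\text{ is stably 1-equivalent to the empty map.}
\end{equation}

It remains to remove $E$.  Call a tame map with $O(e)$ edges {\em reducible} if there is a sequence $E=E_0,E_1,...,E_d=\emptyset$ of maps with $O(e)$ edges in which consecutive terms are stably 1-equivalent, using $O(e)$ spheres and tubes.  Here $d$ may depend on $\gamma$, but the exponent in ``small'' is to be absolute.

We claim that the maps $E$ above, and more generally all maps which are tame with the same absolute exponent, are reducible.  Use Lemma~\ref{le:layer} to split each component into about $R$ nearly equal parts, and repeat $O(1/\gamma)$ times until only spheres and tori remain.  A torus is a sphere with a tube.  Each splitting consists of cuttings and of redrawings with $O(Re)$ crossings.  By the first paragraph and (\ref{eq:theta}), each of these is a stable 1-equivalence, except that it produces additional maps with $O(e/R)$ edges.  These are reducible by induction.  The induction has depth $O(1/\gamma)$, which proves the claim.

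We now make all $d$ steps at once, by the Eilenberg swindle.  By (\ref{eq:pair}) we can pass from $E_0$ to
\[ E_0\sqcup(E_1^-\sqcup E_1)\sqcup...\sqcup(E_{d-1}^-\sqcup E_{d-1}).\]
Replace each $E_i$ by $E_{i+1}$ simultaneously, leaving the mirror images alone.  Then cancel all the pairs by (\ref{eq:pair}).  This composes only three stable equivalences, so the exponent does not depend on $d$.  Thus $E$ is stably 1-equivalent to the empty map.

For each move of the given chain $e=O(n)$, so we have used $O(n/R)$ spheres and tubes, besides the few tubes for cuttings.  These are also $O(n/R)$ when $\gamma$ is small.
\end{proof}

\subsection{Moving tubes.}
Say that a connected map with $\Theta(n)$ edges {\em mixes rapidly} if its degrees, its face degrees and the mixing time of lazy random walk on its vertices are $(\log n)^{O(1)}$.  The next proof uses random intermediate positions, as in Valiant's routing scheme \cite{ValSch}.

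\begin{lemma} \label{le:route}
Any two stabilisations of a rapidly mixing map which have no spheres and the same number $k\leq n^{1-\gamma/2}$ of tubes are $1$-equivalent.
\end{lemma}
\begin{proof}
Regard each hole as sitting at a vertex.  We show that, with probability $1-o(1)$, either stabilisation is 1-equivalent to the one in which the $2k$ holes sit at independent stationary vertices.  By the first remark above, holes can be rearranged in one step within disjoint connected sets of small size.

Put $B=n^{\gamma/10}$.  Partition the vertices into connected sets of size between $B$ and $Bn^{o(1)}$.  In each set gather the holes into one {\em bag}, at a vertex chosen at random with probability proportional to its degree.  Move each bag along an independent random walk of length $(\log n)^{O(1)}$, long enough for the joint law of the endpoints to be within $o(1)$ of stationarity.  Then repeatedly split each bag into at most $B$ nearly equal bags, and move these along further such walks.  Each original bag has $O(R^C)$ holes, so after $O(C)$ stages all the holes are separate, and their positions have the required law up to $o(1)$.

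In any one stage, the walks leaving a bag cover a connected set, and these sets are independent, up to an event of probability $o(1)$.  Suppose that each has at most $v$ vertices, and that on average at most $p$ of them contain a given vertex.  In the first stage we can take $v=n^{o(1)}$ and $p=n^{o(1)}/B$.  Later we can take $v=Bn^{o(1)}$ and $p=kn^{o(1)-1}$.  So always $vp\leq n^{-\gamma/20}$.  The expected number of trees of $j$ intersecting sets is at most $n(4vp)^{j-1}$.  Hence, with probability $1-o(1)$, every component of their union consists of $O(1/\gamma)$ sets.  These components are small, so the stage is a single step.
\end{proof}

\subsection{Distances.}

\begin{lemma} \label{le:metric}
If $X$ and $Y$ are thick and $T(X)$ is $L$-equivalent to $T(Y)$, then $e^{d_L(X,Y)}$ and $e^{d_T(X,Y)}$ are at most a small multiple of $L$.
\end{lemma}
\begin{proof}
For an $L_i$-close pair, push each edge of one map onto the boundaries of the faces of the other through which it passes.  Composing, we find that each edge of either triangulation is homotopic to a path with at most $L'$ edges in the other, and that these paths use each edge at most $L'$ times in all.  Here $L'$ is a small multiple of $L$.  So hyperbolic lengths of closed geodesics change by a factor $O(L')$.  By Thurston's theorem \cite{ThuMin}, the supremum of the ratios of lengths is the least Lipschitz constant of a homeomorphism in the homotopy class.

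For weights $\rho\geq0$ on the edges of a triangulation, let $\ell_{\rho}(z)$ be the least weight of an edge path in the free homotopy class $z$, and put ${\rm ext}(z)=\sup_{\rho}\ell_{\rho}(z)^2/\sum\rho^2$.  By Cauchy-Schwarz, pulling weights back along the paths above multiplies $\sum\rho^2$ by at most $L'^2$.  So ${\rm ext}(z)$ changes by a factor at most $L'^2$.

On a thick surface ${\rm ext}(z)$ is comparable to extremal length.  In one direction, turn weights into the conformal metric given at each point by the largest weight of a nearby edge.  In the other, give each edge its mean length in a conformal metric when the vertices are moved at random by a small fixed amount.  Neither operation decreases length, or increases area, by more than a bounded factor.  By Kerckhoff's theorem \cite{KerAsy}, the supremum of the ratios of extremal lengths is the least dilatation in the homotopy class.  This is therefore $O(L'^2)$.
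\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{th:main}]
The lower bounds were proved after Lemma~\ref{le:vol}.  Fix $\alpha>0$.  By Theorem~\ref{th:mirz}, at the expense of probability $\alpha$ we may condition $X$ and $Y$ to be thick, for a suitable $\delta$, and to have Cheeger constant bounded below.  Their triangulations are then generic by Lemma~\ref{le:vol}.  They are also expanders, since isoperimetric constants pass to discretisations of bounded geometry \cite{KanRou}.

The constants of the chain in Theorem~\ref{th:maps} depend on $\alpha$ and $\delta$, and not on the laws of the maps.  So we can now choose $\gamma$ such that Lemma~\ref{le:stable} applies and all small factors below are at most $n^{\alpha}$.  Put $k=\lfloor n^{1-\gamma/2}\rfloor$.

Apply Lemma~\ref{le:handle} repeatedly to find $k$ disjoint handles in $T(X)$, each with $O(\log n)$ edges.  Collapse each to a vertex, giving a map $X_0$ of size $n-2k$.  It is generic, since $T(X)$ can be recovered from it in $n^{o(n)}$ ways.  It mixes rapidly, being a contraction of an expander.  A neighbourhood of each handle is a one-holed torus with $O(\log n)$ edges, so $T(X)$ is 1-close to $X_0$ with $k$ tubes added.  Define $Y_0$ in the same way.

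By Theorem~\ref{th:maps} and Lemma~\ref{le:stable}, with probability at least $1-\alpha$ the maps $X_0$ and $Y_0$ have $n^{1/3+\alpha}$-equivalent stabilisations with $O(n^{1-\gamma})$ spheres and tubes.  On each side, join the spheres by further tubes to distinct faces of $X_0$ or $Y_0$, and carry these tubes to the other side.  Each sphere becomes a disc in a face, so we now have stabilisations with tubes alone.  The genera agree, so the numbers of tubes agree.  Add and carry more tubes until this number is $k$.

By Lemma~\ref{le:route} the two stabilisations are 1-equivalent to $T(X)$ and $T(Y)$.  Lemma~\ref{le:metric} now bounds both distances by $(\frac13+2\alpha)\log n$.  Since $\alpha$ was arbitrary, the theorem follows.
\end{proof}

\section{Consequences} \label{sec:use}
\subsection{Balls and crossing numbers.}
Fix $\epsilon>0$.  The first two statements hold for either metric.
\begin{enumerate}
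\item[(i)] With probability tending to 1, the ball of radius $(\frac13+\epsilon)\log g$ about a random surface has volume $(1-o(1))V_g$, and the ball of radius $(\frac13-\epsilon)\log g$ has volume $o(V_g)$.
\item[(ii)] Theorem~\ref{th:main} holds for any two laws which have density at most $g^{o(g)}$ with respect to the Weil-Petersson probability measure, and which are supported on surfaces with systole and Cheeger constant bounded below.
\item[(iii)] Take two independent uniformly random trivalent one-face maps of genus $g$.  With probability tending to 1, the least number of crossings with which they can be superimposed, their joint crossing number in the sense of Negami \cite{NegCro}, is $g^{4/3+o(1)}$.
\end{enumerate}
Statement (i) follows from Fubini's theorem.  For (ii), the proof used only the two geometric bounds and the fact that each triangulation has probability at most $n^{-n+o(n)}$.

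\begin{proof}[Proof of (iii).]
A random trivalent ribbon graph with $4g-2$ vertices has one face with probability of order $1/g$.  So these maps are generic, and Lemma~\ref{le:count} gives the lower bound.  The usual union bound shows that, except with probability $o(1/g)$, all sets containing between $\log g$ vertices and half of the vertices expand by a fixed factor.  Hence, after triangulating its face in a zigzag, the map mixes rapidly with high probability.  The proof of Theorem~\ref{th:main} shows that the two triangulations are $n^{1/3+\alpha}$-equivalent.

Finally, crossings per edge multiply along a sequence of close pairs, up to small factors.  For inside each face of an intermediate map, the arcs of the two neighbouring maps can be straightened so that any two cross a small number of times.  So there is a drawing with at most $n^{4/3+2\alpha}$ crossings.
\end{proof}

\subsection{Finer questions.}
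The proof gives no rate of convergence in Theorem~\ref{th:main}.  The volume $V_g$ is known far more precisely than we have used, and it is natural to ask whether the typical distance is $\frac13\log g+O(\log\log g)$.  The proof also uses the randomness of both surfaces.  We do not know whether statement (i) holds for every centre with systole and Cheeger constant bounded below.

Our deformation is built for the purpose and is not the Teichm\"uller flow.  Theorem~\ref{th:main} shows that geodesics of length $(\frac13+o(1))\log g$ from a typical surface can reach almost all of $\modm_g$.  It leaves open whether the endpoint of a random geodesic of that length is nearly equidistributed.

\end{document}
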